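\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\leq{\leqslant}\renewcommand\geq{\geqslant}
\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}\newcommand\HH{\mathbb H}
\newcommand\Af{\mathbb A_f}\newcommand\Qb{{\overline\Q}}
\newcommand\End{\operatorname{End}}\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}\newcommand\Tr{\operatorname{Tr}}
\newcommand\Nrd{\operatorname{Nrd}}\newcommand\Lie{\operatorname{Lie}}
\newcommand\rk{\operatorname{rank}}\newcommand\vol{\operatorname{vol}}
\newcommand\covol{\operatorname{covol}}\newcommand\Cl{\operatorname{Cl}}
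\newcommand\cO{\mathcal O}\newcommand\cC{\mathcal C}
\newcommand\cF{\mathcal F}\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}\newcommand\cL{\mathcal L}
\newcommand\fg{\mathfrak g}\newcommand\fm{\mathfrak m}
\newcommand\fl{\mathfrak l}\newcommand\fp{\mathfrak p}

\title[Sparsity for the conjectures of Coleman and Elkies]
{Abelian varieties with many endomorphisms: sparsity for the conjectures of
Coleman and Elkies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11G18, 14K15.}
\keywords{Abelian varieties of $\GL_2$-type, $k$-varieties, building blocks,
Coleman's conjecture, determinant method.}

\begin{document}
\begin{abstract}
Coleman conjectured that abelian varieties of bounded dimension over number
fields of bounded degree have finitely many endomorphism rings. Elkies
conjectured that $\Q$-curves without complex multiplication have bounded
degree. We prove that Coleman's conjecture, and the bound on fields of
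definition predicted by the analogue of Elkies' conjecture for $k$-varieties
with a given center, hold with $O(X^\varepsilon)$ exceptions of Faltings
height at most $\log X$. This is done in every dimension, for a class of
varieties that includes all building blocks with totally real center and all
simple non-CM varieties of prime dimension. Both results follow from a single
counting estimate, which is uniform in the endomorphism ring and in the field
of definition.
\end{abstract}
\maketitle

\section{Introduction}
Over a number field $k$, the abelian varieties of $\GL_2$-type are those $A$
for which $\End^0_k(A)$ is a field of degree $\dim A$. Their absolutely simple
factors were determined by Ribet \cite{ribet} and Pyle \cite{pyle} for $k=\Q$,
and by Guitart \cite{guitart} in general. Leaving complex multiplication aside,
they are the \emph{building $k$-blocks}. Such a variety $B/\Qb$ is a
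\emph{$k$-variety}: for every $\sigma\in G_k$ there is an isogeny
$\mu_\sigma\colon{}^\sigma B\to B$ compatible with all endomorphisms. In
addition, $\End^0(B)$ is a division algebra of index $t\leq2$ over its center
$F$, and $t[F:\Q]=\dim B$. This paper is concerned with how many of these
varieties there are, and with which endomorphism rings and fields of
definition they have.

The expected answer is given by two uniformity conjectures. Coleman's
conjecture \cite{bfgr} says that only finitely many rings $\End_L(A)$ occur,
when $A$ has fixed dimension and is defined over a number field $K$ of bounded
degree, and $L$ is any extension of $K$. Elkies' conjecture \cite{elkies}
bounds the degree of the isogenies relating a non-CM $\Q$-curve to its
conjugates, for a suitable curve in the isogeny class. It implies that every
$\Q$-curve without CM is isogenous to one defined over a field of bounded
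degree, and one expects the same of building $k$-blocks with totally real
center. Coleman's conjecture is known for CM varieties \cite{os}; see
\cite{osz} for one-parameter families and for its relation with other
conjectures. The main general result depends on the height. Write $h(A)$ for
the stable Faltings height, $\End(A)$ for the geometric endomorphism ring, and
$\Delta(A)=|\det\Tr(e_ie_j)|$ for its discriminant, where $(e_i)$ is a
$\Z$-basis and the trace is taken on $H_1(A,\Q)$.

\begin{theorem}[Masser--W\"ustholz \cite{mw}]\label{thm:MW}
There is a constant $C=C(g)$ such that, for $h\geq2$, every principally
polarized $A$ of dimension $g$ with $h(A)\leq h$, defined over a number field
of degree at most $d$, satisfies $\Delta(A)\leq(dh)^C$.
\end{theorem}

We remove the dependence on the height, at the cost of an exceptional set of
subpolynomial size.

\begin{theorem}\label{thm:GL2}
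Fix $g\geq1$ and $\varepsilon>0$.
\begin{enumerate}
\item For each $d$ there is a finite set of rings $\cR$ with the following
property. Consider the $g$-dimensional varieties $A$ of $\GL_2$-type over
number fields $K$ of degree at most $d$ having a real place. Those with
$h(A)\leq\log X$ and $\End_L(A)\notin\cR$ for some $L/K$ fall into
$O(X^\varepsilon)$ isomorphism classes over $\Qb$. If $g$ is prime, the same
holds for all absolutely simple varieties of dimension $g$ over all fields of
degree at most $d$.
\item Let $k$ be a number field, and let $\cF$ consist either of one totally
real field or of all real quadratic fields. Consider the isogeny classes of
the building $k$-blocks $B$ of dimension $g$ with center in $\cF$ and
$h(B)\leq\log X$. There are an integer $n$ and a finite set of algebras, both
independent of $X$, such that all but $O(X^\varepsilon)$ of these classes
contain a variety defined over an extension of $k$ of degree at most $n$, and
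have their endomorphism algebra in that set.
\end{enumerate}
\end{theorem}

For comparison, a single rational family, such as that of the $\Q$-curves of
degree $2$, contributes a positive power of $X$. In (2) no bound is imposed on
the field of definition, nor on the dimension of a $\GL_2$-type variety having
$B$ as a factor. The finite sets and the integer $n$ depend on $\varepsilon$,
and we do not prove the conjectures themselves.

Our argument uses only one property of building blocks, which concerns their
Mumford--Tate group. We call the varieties that have it \emph{primitive}
(Definition \ref{def:primitive}). Section \ref{sec:primitive} deals with this
larger class and contains the proof of our main result.

\begin{theorem}\label{thm:main}
There are constants $C,\eta>0$, depending only on $g$, such that the following
holds for all $d\geq1$, $h\geq2$ and $D\geq1$. The number of
$\Qb$-isomorphism classes of principally polarized primitive varieties $A$ of
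dimension $g$, defined over number fields of degree at most $d$, with
$h(A)\leq h$ and $\Delta(A)\geq D$, is at most
\[
\exp\Bigl(\frac{Cd^3h}{D^{\eta}}+Cd\log(dh)\Bigr).
\]
\end{theorem}

The proof relies on the determinant method of Bombieri--Pila \cite{bp} and
Heath-Brown \cite{hb}. The idea of iterating this method on a moduli space all
of whose subvarieties have large degree is due to Ellenberg, Lawrence and
Venkatesh \cite{elv}, who applied it to integral points; see also \cite{bm}.
The closest results on rational points are those of Memariansorkhabi, for ball
quotients of large systole \cite{mem1} and for torsion covers of a Hilbert
modular variety as the level grows \cite{mem2}. Here there is no growing level,
and the Shimura variety itself varies. The new geometric input is an analogue
of Theorem \ref{thm:MW} over function fields: a curve along which all the
endomorphisms of $A$ persist has degree at least a power of $\Delta(A)$
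(Theorem \ref{thm:geometric}). It is essential that the bound is a power. In
Section \ref{sec:GL2} we attach to each $k$-variety a principally polarized
variety whose field of definition has degree $\Delta^{o(1)}$, and Theorem
\ref{thm:GL2} then follows from Theorem \ref{thm:main}.

\section{Primitive abelian varieties}\label{sec:primitive}
We view $\Qb$ as a subfield of $\C$. In this section $C$ denotes a positive
constant that depends only on $g$ and may change from one occurrence to the
next. For a complex abelian variety $A\neq0$ we put $\Lambda=H_1(A,\Z)$ and
$R=\End(A)$, and we let $\fg\subseteq\End(\Lambda_\Q)$ be the Lie algebra of
the derived Mumford--Tate group.

\begin{definition}\label{def:primitive}
The variety $A$ is \emph{primitive} if $R_\Q$ is a simple algebra, $R_\Q$ is
the commutant of $\fg$, and no irreducible $\fg_\C$-submodule of $\Lambda_\C$
is a tensor product of two $\fg_\C$-modules of dimension greater than $1$.
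\end{definition}

\begin{remark}\label{rem:examples}
This property is preserved by isogenies and powers. A building block with
totally real center is primitive. Indeed, its Hodge group is semisimple, and
the irreducible submodules of $\Lambda_\C$ have dimension
$2\dim B/(t[F:\Q])=2$. A simple non-CM variety of prime dimension is primitive
as well, because its Hodge group is the full centralizer of $R_\Q$ in the
symplectic group \cite{tankeev,ribet-hodge}. So is any variety with Hodge group
$\Sp_{2g}$. Some hypothesis is natural in Theorem \ref{thm:main}: one variety
$A_0$ of large discriminant gives rise to exponentially many (in $h$) products
$A_0\times E$ with $E$ an elliptic curve.
\end{remark}

Suppose that $A$ is principally polarized, with Riemann form $\psi$ and Rosati
involution $\dagger$. The norm $\|\varphi\|^2=\Tr(\varphi\varphi^\dagger)$
makes $R$ a Euclidean lattice of covolume $\Delta(A)^{1/2}$ whose nonzero
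vectors have length at least $1$. By Minkowski's second theorem, any nonzero
sublattice $\fl\subseteq R$ has a basis of vectors of length at most
$C\covol(\fl)$.

Let $S/\Q$ be the fine moduli space of principally polarized varieties of
dimension $g$ with level $3$ structure, and let $A_x$ be the variety attached
to a point $x$. Each component of $S_\C$ is the quotient of the Siegel space
$\HH$ by $\Gamma=\Gamma(3)$, which acts freely. We embed the minimal
compactification $\overline S$ in some $\PP^M_\Q$ by a power of the Hodge line
bundle. The degree of a subvariety is that of its closure in $\PP^M$.

\begin{proposition}\label{prop:rigid}
Let $Y\subseteq S_\C$ be a closed irreducible curve with normalization $Y'$.
Let $x\in Y$ be such that $A_x$ is primitive and
\begin{equation}\label{eq:rank}
\rk\End(A_y)\geq\rk\End(A_x)\qquad\text{for all }y\in Y.
\end{equation}
Then $R=\End(A_x)$ is the endomorphism ring of a very general fiber, and
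$R_\Q$ is the commutant of the monodromy of $\pi_1(Y')$ on $\Lambda_\Q$.
\end{proposition}
\begin{proof}
After parallel transport, the generic Mumford--Tate group contains that of
$A_x$. So the generic endomorphism algebra is contained in $R_\Q$, and it
equals $R_\Q$ by \eqref{eq:rank}. Intersecting with $\End(\Lambda)$ gives the
first claim.

Let $\fg'\supseteq\fg$ be the Lie algebra of the generic derived Mumford--Tate
group, and let $\fm$ be that of the algebraic monodromy group. Then $\fm$ is an
ideal of $\fg'$ by \cite[Theorem 1]{andre}, and $\fm\neq0$ because the period
map is not constant. Write $\fg'=\fm\oplus\fm'$. An irreducible
$\fg_\C$-submodule $W$ of $\Lambda_\C$ is the image of an idempotent of
$R_\C$, so it is stable under $\fg'$. It is therefore the tensor product of an
$\fm_\C$-module and an $\fm'_\C$-module. As $A_x$ is primitive, one of $\fm$
and $\fm'$ acts trivially on $W$. The isotypic components of $\Lambda_\C$ are
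conjugate under $\operatorname{Aut}(\C)$, since $R_\Q$ is simple. Hence $\fm$
acts nontrivially on all of them, and $\fm'=0$. This shows that $R_\Q$ is the
commutant of $\fm$.

It follows that $\pi_1(Y')$ acts on $R$ by conjugation. It acts by isometries,
hence through a finite group, and it acts trivially modulo $3$. So the action
is trivial.
\end{proof}

It is convenient to say that $A$ is a \emph{high power} if it is isogenous to
$B^r$ with $B$ simple and $r\geq3$. The geometric result behind Theorem
\ref{thm:main} is the following.

\begin{theorem}\label{thm:geometric}
In the situation of Proposition \ref{prop:rigid}, suppose that $A_x$ is a high
power. Then $\Delta(A_x)\leq C(\deg Y)^C$.
\end{theorem}

To prove it we count the principally polarized families over $Y'$ that are
isogenous to the given one. We bound their number from below in terms of
$\Delta(A_x)$, and from above in terms of $\deg Y$.

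\subsection*{Class numbers of unitary groups}
Let $A$ be a principally polarized high power, and let $\Delta=\Delta(A)$. Let
$U$ be the $\Q$-group defined by $uu^\dagger=1$ in $R_\Q$, and let $G\subseteq
U$ be the kernel of the reduced norm. By Albert's classification, $G$ is the
restriction of scalars of a form of $\mathrm{SO}_N$, $\Sp_N$ or
$\mathrm{SL}_N$ with $N\geq3$, and $G(\R)$ is compact. The simple
$R_\C$-modules are irreducible and pairwise non-isomorphic under $\Lie G$.
Hence $\Lie G$ generates the algebra $R_\Q$.

Observe also that $R/pR$ is semisimple when $p\nmid\Delta$, because its radical
lies in the kernel of the trace form. In that case $R\otimes\Z_p$ is an Azumaya
algebra over an \'etale $\Z_p$-algebra.

\begin{lemma}\label{lem:class}
Let $K=U(\Af)\cap(R\otimes\widehat\Z)$. Then
$\#\,U(\Q)\backslash U(\Af)/K\geq\Delta^{1/C}/C$.
\end{lemma}
\begin{proof}
Put $K_G=K\cap G(\Af)=\prod_pK_p$, and let $c$ be the cardinality of
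$G(\Q)\backslash G(\Af)/K_G$. Suppose that $u_0$ and $\gamma u_0\kappa$ lie in
$G(\Af)$, with $\gamma\in U(\Q)$ and $\kappa\in K$. Then
$\Nrd\gamma=(\Nrd\kappa)^{-1}$ is an algebraic integer all of whose absolute
values are $1$, so it is a root of unity of bounded degree. For fixed $u_0$,
this root of unity determines the class of $\gamma u_0\kappa$ in
$G(\Q)\backslash G(\Af)/K_G$. So it suffices to bound $c$ from below.

Let $\fl=R\cap\Lie G$. At every place we use the measure attached to the
invariant form of top degree that takes the value $1$ on a basis of $\fl$. The
Tamagawa number of $G$ is $1$ or $2$ (see \cite{weil,kottwitz}), so
\begin{equation}\label{eq:mass}
1\leq c\,\vol(G(\R))\prod_p\vol(K_p).
\end{equation}
There are finitely many possibilities for $G(\R)$ together with its
representation on $\Lambda_\R$. Hence $\vol(G(\R))\leq C/\covol(\fl)$.

If $p\nmid2\Delta$, then $K_p$ is the group of $\Z_p$-points of a semisimple
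group scheme $\mathcal G$ with Lie algebra $\fl\otimes\Z_p$. Thus
$\vol(K_p)=p^{-\dim G}\#\mathcal G(\mathbb F_p)\leq(1+p^{-2})^C$.

We claim that $\vol(K_p)\leq C$ for every $p$. Let $p$ be odd. The kernel of
$K_p\to R/pR$ is $\exp(p\fl\otimes\Z_p)$, which has volume $p^{-\dim G}$. The
image lies in the special fiber of the flat closure of $G$ in the affine space
attached to $R$. This fiber has dimension $\dim G$ and degree at most
$\deg G\leq C$, so it has at most $Cp^{\dim G}$ rational points. For $p=2$ we
reduce modulo $4$ instead, and use $\#R/4R\leq C$.

Now \eqref{eq:mass} gives $c\geq\covol(\fl)\,C^{-1-\omega(\Delta)}$, where
$\omega$ counts prime divisors. The words of length at most $4g^2$ in a short
basis of $\fl$ span $R_\Q$, so $\Delta\leq C\covol(\fl)^C$. The lemma follows,
since $C^{\omega(\Delta)}=\Delta^{o(1)}$.
\end{proof}

\subsection*{Isogenous families over a curve}
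For the upper bound we realize the isogenous families as algebraic solutions
of one differential equation, and we apply B\'ezout's theorem to their initial
conditions. Counting arguments of this kind appear in \cite{hp}, and the
rigidity statement that we use goes back to Faltings \cite{faltings-ar}. We
need a multiplicity estimate. A polynomial bound was given by Gabrielov
\cite{gabrielov}, and the following form is due to Binyamini \cite{binyamini}.

\begin{theorem}\label{thm:mult}
Let $v$ be a polynomial vector field of degree at most $a$ on $\C^n$ that does
not vanish at a point $p$. A polynomial of degree at most $b$ either vanishes
identically on the trajectory of $v$ through $p$, or vanishes on it at $p$ to
order at most $2^{n+1}(b+(n-1)a)^n$.
\end{theorem}

\begin{proposition}\label{prop:families}
Let $Y$ be as in Proposition \ref{prop:rigid}, of degree $\delta$, and let
$S^0$ be the component of $S_\C$ containing it. Let $y_0$ be a smooth point of
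$Y$. Consider the morphisms $f\colon Y'\to S^0$ whose polarized variation of
rational Hodge structure is isomorphic to the given one. Then the points
$f(y_0)$ form a set of cardinality at most $C\delta^C$.
\end{proposition}
\begin{proof}
\emph{The differential equation.} Let $P\to S^0$ be the variety of symplectic
bases of the de Rham homology whose first $g$ vectors span the Hodge subspace.
Regard $\HH$ as an open subset of the Lagrangian Grassmannian. Then $P(\C)$ is
the quotient by $\Gamma$ of the set of matrices $\Pi\in\Sp_{2g}(\C)$ whose
first $g$ columns span a point of $\HH$. The form $\theta=\Pi^{-1}d\Pi$ is the
matrix of the Gauss--Manin connection, so it is algebraic, and it trivializes
the tangent bundle of $P$. For $\xi\in\mathfrak{sp}_{2g}(\C)$, let $v_\xi$ be
the vector field with $\theta(v_\xi)=\xi$.

Independently of $Y$, fix a finite affine open cover $(P_j)$ of $P$, and a
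finite affine open cover of $S^0$ with a section of $P$ over each member. We
require each of these open sets to lie over a standard chart of $\PP^M$, and we
fix closed embeddings of them in affine spaces. Let $\Omega\subseteq\C^N$ be a
member of the second cover containing $y_0$, and let $e$ be its section. Near
$y_0$, the curve $Y\cap\Omega$ is cut out transversally by $N-1$ polynomials of
degree at most $C\delta$. The maximal minors of their Jacobian matrix form a
vector field $w$ of degree at most $C\delta$, which is tangent to $Y$ and
nonzero at $y_0$. Put $\xi=(e^*\theta)(w)$. The vector field $v=w+v_{\xi}$ on
$(Y\cap\Omega)\times P_j$ extends to a polynomial vector field of degree at
most $C\delta$ on the ambient affine space.

Let $\tau\colon\widetilde Y\to\HH$ be the period map on the universal cover of
$Y'$, and let $\Pi_e$ be the matrix of $e$ near $y_0$. The trajectory of $v$
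through $(y_0,p)$ is the graph of $y\mapsto\gamma_p\Pi_e(y)$, where
$\gamma_p=\Pi(p)\Pi_e(y_0)^{-1}$. Locally we can choose $\gamma_p$ continuously
in $p$. Projecting to $S^0$ we obtain a germ $f_p\colon(Y,y_0)\to S^0$ with
period map $\gamma_p\tau$.

\emph{The algebraic solutions.} Let $\cL$ be the space of restrictions to $Y$
of polynomials of degree at most $\delta$ in the coordinates of the standard
chart containing $\Omega$. Let $\Sigma_j$ be the set of $p\in P_j$ with the
following property: for each coordinate $z$ of the chart below $P_j$, there is
a nonzero pair $(a,b)\in\cL^2$ with $a=b\cdot(z\circ f_p)$. For such $p$ the
germ $f_p$ is a rational map on $Y$.

For each $z$, this condition says that a Wronskian of $2\dim\cL$ functions,
taken with respect to $v$, vanishes identically on the trajectory. The
Wronskian is a polynomial of degree at most $C\delta^C$. By Theorem
\ref{thm:mult}, it vanishes on the trajectory if and only if its derivatives
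along $v$ of order at most $C\delta^C$ vanish at $(y_0,p)$. So $\Sigma_j$ is
defined by equations of degree at most $C\delta^C$ in a fixed affine space. By
B\'ezout's theorem it has at most $C\delta^C$ irreducible components.

Let $f$ be as in the statement. Its period map is $\gamma\tau$ with
$\gamma\in\Sp_{2g}(\Q)$, so $f=f_{p_0}$ for some $j$ and some $p_0\in P_j$. We
check that $p_0\in\Sigma_j$. In characteristic $0$, isogenous semi-abelian
schemes have isomorphic Hodge bundles. Hence $f^*\cO(1)$ has degree $\delta$ on
the smooth completion of $Y'$, and $z\circ f$ has at most $\delta$ poles. The
functions $a-b\cdot(z\circ f)$ therefore lie in a space of dimension at most
$\delta^2+\delta+1$. A generic projection of $Y$ to the plane shows that
$2\dim\cL\geq\delta^2+3\delta$, which is larger. So $p_0\in\Sigma_j$.

\emph{Rigidity.} It remains to show that $p\mapsto f_p(y_0)$ is constant on a
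neighborhood of $p_0$ in $\Sigma_j$. This map is the projection $P\to S^0$, so
it will then be constant on each irreducible component through $p_0$.

Let $p\in\Sigma_j$. By analytic continuation, the holomorphic map
$\gamma_p\tau$ from $\widetilde Y$ to the Lagrangian Grassmannian sends the
complement of a discrete set into $\HH$. Since $\HH$ is a bounded convex domain
in an affine chart, the maximum principle shows that it sends all of
$\widetilde Y$ into $\HH$. It lifts $f_p$, so it is equivariant for a
homomorphism $\rho_p\colon\pi_1(Y')\to\Gamma$. The group $\pi_1(Y')$ is
finitely generated, and $\Gamma$ acts freely and properly discontinuously.
Hence $\rho_p=\rho_{p_0}$ for $p$ near $p_0$.

For such $p$, the maps $f_p$ and $f_{p_0}$ define two variations of Hodge
structure on the same local system, polarized by the same form $\psi$. Let $J'$
and $J$ be the corresponding complex structures at $y_0$. By the theorem of the
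fixed part \cite[\S4]{deligne}, the monodromy invariant maps from one variation
to the other form a Hodge substructure. It contains the identity, so it
contains $J'J^{-1}$. By Proposition \ref{prop:rigid} we have $J'J^{-1}\in
R_\R$, and therefore $J'$ commutes with $J$. Thus $J'J^{-1}$ is an involution.
It has no eigenvalue $-1$, because $\psi(\cdot,J\cdot)$ and
$\psi(\cdot,J'\cdot)$ are both positive definite. So $J'=J$, and
$f_p(y_0)=f_{p_0}(y_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geometric}]
Let $y_0\in Y$ be very general, so that $\End(A_{y_0})=R$. For $u\in U(\Af)$
put $\Lambda_u=\Lambda_\Q\cap u(\Lambda\otimes\widehat\Z)$. This lattice is
self-dual for $\psi$. The monodromy commutes with $u$, so it preserves
$\Lambda_u$ and acts trivially on $\Lambda_u/3\Lambda_u$. Thus $\Lambda_u$
defines a morphism $Y'\to S^0$ as in Proposition \ref{prop:families}. An
isomorphism between the polarized fibers at $y_0$ attached to $u$ and $u'$ is
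an element of $U(\Q)$ that maps $\Lambda_u$ to $\Lambda_{u'}$. It exists only
if $u'\in U(\Q)uK$. Lemma \ref{lem:class} and Proposition \ref{prop:families}
now give $\Delta(A_x)^{1/C}\leq C(\deg Y)^C$.
\end{proof}

\subsection*{Degrees of endomorphism loci}
The next lemma provides the varieties on which the counting starts.

\begin{lemma}\label{lem:loci}
For $\Delta_1\geq1$ there is a finite set of closed $\Q$-irreducible
subvarieties of $\overline S$, of total degree at most $C\Delta_1^C$, with the
following property. Let $x\in S(\Qb)$ be such that $A_x$ is a high power and
$\Delta(A_x)\leq\Delta_1$. Then $x$ lies on a member $Z$ of this set such that
$\rk\End(A_y)\geq\rk\End(A_x)$ for all $y\in Z(\C)\cap S(\C)$.
\end{lemma}
\begin{proof}
Let $Z_x\subseteq\overline S_\C$ be the Zariski closure of the germ at $x$
along which all the endomorphisms of $A_x$ deform. This germ is the fixed locus
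of a set of holomorphic isometries (the $u_i$ below), so it is smooth, and
$Z_x$ is irreducible. The inequality on ranks holds on the germ. Hence it holds
at very general points of $Z_x$, and by specialization on all of $Z_x\cap S$.
The germ is determined by the formal deformations of $A_x$, so
$Z_{\sigma x}=\sigma Z_x$ for $\sigma\in\operatorname{Aut}(\C)$. It is
therefore enough to bound the total degree of the distinct varieties $Z_x$.

Take a basis $(e_i)$ of $R$ with $\|e_i\|\leq C\Delta_1$. Put
$s_i=e_i-e_i^\dagger$ and $u_i=(1+s_i)(1-s_i)^{-1}\in\Sp_{2g}(\Q)$. The $s_i$
span $\Lie U$ and $s_i\in\Q[u_i]$, so the $u_i$ generate $R_\Q$. The integer
$N=\prod_i\det(1-s_i)$ is at most $C\Delta_1^C$, and the matrices
$Nu_i^{\pm1}$ are integral. Put $u_0=1$, and let $T$ be the minimal
compactification of $\Gamma(3N^2)\backslash\HH$. The maps $\tau\mapsto u_i\tau$
induce finite morphisms $\pi_i\colon T\to\overline S_\C$. The line bundles
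$\pi_i^*\cO(1)$ are all isomorphic to one globally generated ample bundle $L$,
and $\deg_LT\leq CN^C$.

The locus where all the $\pi_i$ agree is cut out by sections of $L^2$. By
B\'ezout's theorem its irreducible components have total degree at most $CN^C$.
Since $\Gamma$ acts freely, near the period point of $x$ this locus is the
fixed locus of the $u_i$. So $Z_x$ is the image under $\pi_0$ of one of these
components. Finally, the $\pi_i$ depend only on $N$, on the component of $S_\C$
and on the cosets $\Gamma u_i$. Such a coset is determined, up to $C$
possibilities, by the lattice $u_i^{-1}\Z^{2g}$, which lies between $N\Z^{2g}$
and $N^{-1}\Z^{2g}$. So there are at most $C\Delta_1^C$ choices in all.
\end{proof}

\subsection*{Algebraic points on varieties of large degree}
We need a version of the $p$-adic determinant method of \cite{hb} for algebraic
points, with explicit dependence on their degree and on the degree of the
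variety. Heights of points are absolute logarithmic Weil heights.

\begin{lemma}\label{lem:det}
Let $d\geq1$ and $h\geq2$. Let $Z\subseteq\PP^M_\Q$ be an integral closed
subscheme of dimension $m\geq1$ and degree $\delta\geq2d\,M!$. Let $\cP$ be the
set of points of $Z(\Qb)$ of degree at most $d$ and height at most $h$. Then
$\cP$ is covered by at most
\[
\exp\bigl(Cd^3h\,\delta^{-1/m}+Cd\log(\delta dh)\bigr)
\]
hypersurfaces defined over $\Q$, of degree at most $M\delta$, none of which
contains $Z$.
\end{lemma}
\begin{proof}
We may assume that every rational form of degree $\delta$ vanishing on $\cP$
vanishes on $Z$, since otherwise one hypersurface suffices. The space of these
forms is then defined by at most $\binom{\delta+M}{M}$ linear conditions of
height at most $\delta h$. By Cramer's rule it has a basis of integral forms
with coefficients bounded by $\exp(C\delta^Ch)$. The cones over generic
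projections of $Z$ have degree $\delta$, and they cut out $Z$ at its smooth
points. So we can choose members $f_1,\dots,f_{M-m}$ of this basis, and a
maximal minor $J$ of their Jacobian matrix, such that $J$ does not vanish on
$Z$. We take $J=0$ as one of the hypersurfaces.

Define $P$ by
\[
\log P=C_1\bigl(d^2h\,\delta^{-1/m}+\log(\delta dh)\bigr),
\]
with $C_1$ a sufficiently large constant. Let $x\in\cP$ with $J(x)\neq0$. By
the product formula, the sum of $\log N\fp$ over the primes $\fp$ of $\Q(x)$
modulo which $J$ vanishes at $x$ is at most $(\delta dh)^C$. By Chebyshev's
estimate, there is a prime $\fp$ lying over some $p\in[P,2P]$ modulo which $J$
does not vanish at $x$. Let $\zeta$ be the closed point of $\PP^M_\Z$ to which
$x$ reduces. Its residue field has $q$ elements, with
$p\leq q\leq N\fp\leq p^d$, so there are at most $P^{Cd}$ possibilities for
$\zeta$. It suffices to find, for each $\zeta$, one hypersurface containing all
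the points $x$ that give rise to it.

The scheme $f_1=\dots=f_{M-m}=0$ is smooth over $\Z$ at $\zeta$. Its local ring
$(\cO,\fm)$ is regular of dimension $m+1$, so $\#\cO/\fm^T\leq q^{T^{m+1}}$ for
all $T\geq1$. A generic projection maps $Z$ onto a hypersurface of degree
$\delta$ in $\PP^{m+1}$. Hence there are
$H=\binom{\delta+m}{m+1}\geq\delta^{m+1}/(m+1)!\geq2d$ monomials of degree
$\delta-1$ that are linearly independent on $Z$. Let $T$ be the largest integer
with $2dT^m\leq H$. Then $T\geq\delta^{1+1/m}/(Cd)$.

By the pigeonhole principle, some nonzero integral combination $\Phi$ of these
monomials, with coefficients bounded by $q^{T^{m+1}/H}\leq q^{T/2d}$, lies in
$\fm^T$ after dehomogenization. It does not vanish on $Z$. If
$\Phi(x)\neq0$, the product formula gives
\[
T\log q\leq T\log N\fp\leq d\,(\delta h+\log H)+\tfrac12\,T\log q.
\]
This implies $\log P\leq Cd^2h\,\delta^{-1/m}$ with $C$ independent of $C_1$,
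which is false for $C_1$ large. So $\Phi(x)=0$.
\end{proof}

\subsection*{Counting primitive varieties}
We now combine these results in an induction on the dimension, as in
\cite{elv}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A principally polarized variety decomposes uniquely into indecomposable ones,
so $A^3$ determines $A$. Moreover $h(A^3)=3h(A)$ and $\Delta(A^3)=\Delta(A)^9$.
After replacing $g$ by $3g$, it is thus enough to count high powers. They give
points $x\in S(\Qb)$ of degree at most $d'=Cd$. By Faltings' comparison of
heights \cite[\S3]{faltings}, these points have height at most $h'=Ch$. By
Theorem \ref{thm:MW} and Lemma \ref{lem:loci}, each of them is attached to one
of at most $(dh)^C$ varieties, each of degree at most $(dh)^C$. Fix one such
variety $Z_0$, and let $\cP_0$ be the set of points attached to it.

Let $Z\subseteq Z_0$ be a closed $\Q$-irreducible subvariety of positive
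dimension containing a point $x\in\cP_0$. Cutting with hyperplanes through $x$,
we find an irreducible complex curve in $Z$ through $x$ of degree at most
$\deg Z$. It satisfies \eqref{eq:rank}. So Theorem \ref{thm:geometric} gives
\[
\deg Z\geq\delta_0:=D^{1/C_2}/C_2
\]
for a constant $C_2=C_2(g)$. Put $\eta=1/(C_2M)$.

If $\delta_0<2d'M!$ then $D^\eta\leq Cd$. In this case the theorem follows from
Northcott's bound $\exp(Cd^2h)$ for the number of points of $\PP^M$ of degree
at most $d'$ and height at most $h'$.

Otherwise Lemma \ref{lem:det} applies to every $Z$ as above. Together with
B\'ezout's theorem, it shows that if $\deg Z\leq(dh)^C$ then $Z\cap\cP_0$ is
covered by
\[
\exp\bigl(Cd^3hD^{-\eta}+Cd\log(dh)\bigr)
\]
$\Q$-irreducible subvarieties of $Z$ of smaller dimension and of degree at most
$M(\deg Z)^2$. We start from $Z_0$ and repeat this step, discarding the
subvarieties that miss $\cP_0$. After at most $M$ steps all the remaining
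subvarieties have dimension $0$ and degree at most $(dh)^C$. Multiplying the
bounds gives the theorem.
\end{proof}

\section{Varieties of $\GL_2$-type and $k$-varieties}\label{sec:GL2}
In this section we prove both parts of Theorem \ref{thm:GL2} for arbitrary
primitive varieties. Polarizations are no longer part of the data, and we use
the following standard facts. For $A$ defined over $K$, the variety
$Z(A)=(A\times A^\vee)^4$ has a principal polarization over $K$ (Zarhin's
trick), and $h(Z(A))=8h(A)$. All the endomorphisms of $A$ are defined over
$K(A[3])$. Finally, let $A$ and $A'$ be defined over a field of degree $d$ and
isogenous over $\Qb$. By the isogeny theorem \cite[Th\'eor\`eme 1.4]{gr} there
is an isogeny $\varphi\colon A\to A'$ with
\begin{equation}\label{eq:isogeny}
\deg\varphi\leq\bigl(d\max(2,h(A))\bigr)^C,
\end{equation}
where $C$ depends only on the dimension, and
$h(A')\leq h(A)+\frac12\log\deg\varphi$.

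\begin{theorem}\label{thm:coleman}
Given $g$, $d$ and $\varepsilon>0$, there is a finite set of rings $\cR$ with
the following property. The primitive varieties $A/K$ of dimension $g$ with
$[K:\Q]\leq d$, $h(A)\leq\log X$ and $\End_L(A)\notin\cR$ for some $L/K$ fall
into $O(X^\varepsilon)$ isomorphism classes over $\Qb$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:main} we can choose $D$ so that there are
$O(X^{\varepsilon/2})$ varieties $Z(A)$ with $\Delta(Z(A))\geq D$. Each of them
determines the isogeny class of $A$. By \eqref{eq:isogeny}, this class contains
at most $(\log X)^{O(1)}$ of the varieties being counted.

Suppose now that $\Delta(Z(A))<D$. Then $R=\End(Z(A))$ has a basis of bounded
length, so there are finitely many possibilities for $(R,\dagger)$. The ring
$R'=\End_L(Z(A))$ is the fixed ring of a subgroup of the finite group
$\operatorname{Aut}(R,\dagger)$, so there are finitely many possibilities for
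$R'$. We have $\End_L(A)\simeq eR'e\simeq\End_{R'}(eR')$ for an idempotent
$e\in R'$. By the Jordan--Zassenhaus theorem the modules $eR'$ fall into
finitely many isomorphism classes.
\end{proof}

For $k$-varieties the degree of the field of definition is not bounded in
advance, and we have to compare it with a discriminant. Fix a number field $k$,
and let $\cF$ consist either of one number field or of all real quadratic
fields. From now on $C$ may also depend on $k$ and $\cF$. The next proof
extends Elkies' argument on trees \cite{elkies}; see \cite{gm} for surfaces
with quaternionic multiplication.

\begin{proposition}\label{prop:descent}
Let $B$ be a simple $k$-variety of dimension $g$ with center $F\in\cF$. There
is a principally polarized variety $Z$, isogenous to $B^r$ for some $r\leq C$,
that is defined over a number field of degree at most
$C^{1+\omega(\Delta(Z))}$.
\end{proposition}
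\begin{proof}
Let $V=H_1(B,\Q)$, and let $\cC$ be the commutant of $\End^0(B)$ in $\End(V)$.
It is a central simple $F$-algebra, and $V$ is a simple $\cC$-module. We allow
the $\mu_\sigma$ to be quasi-isogenies; they are unique up to $F^\times$. The
maps $\rho(\sigma)=\mu_\sigma\circ\sigma$ on the adelic Tate module
$V\otimes\Af$ define a homomorphism $G_k\to(\cC\otimes\Af)^\times/F^\times$. On
an open subgroup it comes from the usual Galois representation.

For each finite place $v$ of $F$, the image of $G_k$ in
$\cC_v^\times/F_v^\times$ is compact. So it fixes a point of the Bruhat--Tits
building, and it normalizes a hereditary order $\cO_v$. For almost all $v$ we
can take the completion of one fixed maximal order. Hence the $\cO_v$ are the
completions of an $\cO_F$-order $\cO\subseteq\cC$. Let $\nu$ be the number of
primes $p$ for which $\cO/p\cO$ is not semisimple.

Fix a polarization $\lambda$ of $B$, with adjoint involution $\dagger$ on
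$\End(V)$. Since $\mu_\sigma$ is compatible with endomorphisms,
$\mu_\sigma^*\lambda$ and ${}^\sigma\lambda$ induce the same Rosati involution.
Therefore
\begin{equation}\label{eq:multiplier}
\rho(\sigma)^\dagger\rho(\sigma)=\chi(\sigma)\,\alpha_\sigma,
\end{equation}
where $\chi$ is the cyclotomic character and
$\alpha_\sigma=\alpha_\sigma^\dagger\in F^\times$. We now shrink $G_k$ in three
steps.

First, $F_v^\times\cO_v^\times$ has index at most $2g$ in the normalizer of
$\cO_v$, and index $1$ if $\cO_v$ is a matrix ring over $\cO_{F,v}$. So on a
subgroup of index at most $C^\nu$ we have $\rho(\sigma)=a_\sigma u_\sigma$,
with $a_\sigma$ a finite id\`ele of $F$ and $u_\sigma\in\widehat\cO^\times$.

Second, the ideal class of $a_\sigma$ defines a homomorphism from this subgroup
to $\Cl(F)$. If $F$ is fixed, its image has order at most $C$. If $F$ is real
quadratic, taking reduced norms in \eqref{eq:multiplier} gives
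$(a_\sigma)^2=(\alpha_\sigma)$, so the image lies in $\Cl(F)[2]$. This group
has order at most $2^\nu$ by genus theory, because the primes ramified in $F$
are counted by $\nu$. On the kernel we can choose $\mu_\sigma$ so that
$\rho(\sigma)\in\widehat\cO^\times$.

Third, $\alpha_\sigma$ is now a unit. Its class modulo the elements
$\epsilon\epsilon^\dagger$, for $\epsilon\in\cO_F^\times$, defines a
homomorphism to a group of order at most $C$. On the kernel we can arrange that
$\alpha_\sigma=1$ as well. The resulting subgroup is $G_{k'}$, with
$[k':k]\leq C^{1+\nu}$.

Choose an isomorphism of left $\cC$-modules $V^s\simeq\cC$. Let $B'$ be the
variety isogenous to $B^s$ whose homology lattice corresponds to $\cO$,
polarized by a multiple of the product polarization. Then
$\End(B')\simeq\cO^{\mathrm{op}}$, and for $\sigma\in G_{k'}$ the map
$\mu_\sigma$ induces an isomorphism of polarized varieties
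${}^\sigma B'\simeq B'$. After adding a level $3$ structure, $B'$ descends to
an extension of $k'$ of degree at most $C$. Put $Z=Z(B')$. If
$p\nmid\Delta(Z)$ then $\End(Z)/p$ is semisimple, and so is its corner ring
$\End(B')/p$. Hence $\nu\leq\omega(\Delta(Z))$.
\end{proof}

To bound the height of $Z$ in terms of that of $B$ we use the following lemma.
It is probably known to experts, and we include the short argument.

\begin{lemma}\label{lem:height}
Let $A$ be defined over a number field $K$, and let $A_1$ be isogenous to $A$
over $\Qb$. There is a variety $A_2/K$, isogenous to $A$ over $K$, with
$h(A_2)\leq h(A_1)$.
\end{lemma}
\begin{proof}
We claim that for finite subgroups $G_1,G_2\subseteq A(\Qb)$ we have
\begin{equation}\label{eq:submodular}
h(A/(G_1+G_2))+h(A/(G_1\cap G_2))\leq h(A/G_1)+h(A/G_2).
\end{equation}
We may assume that $G_1\cap G_2=0$. We work over a field $K'$ over which the
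groups are defined and $A$ is semistable. Let $\mathcal G$ and $\mathcal G'$ be
the kernels of $A\to A/G_2$ and $A/G_1\to A/(G_1+G_2)$ on the connected N\'eron
models. By \cite[Lemma 5]{faltings},
\[
h(A/G_2)-h(A)=\tfrac12\log\#G_2-[K':\Q]^{-1}\log\#\omega_{\mathcal G},
\]
where $\omega_{\mathcal G}$ is the module of invariant differentials, and
similarly for $\mathcal G'$. The natural map $\mathcal G\to\mathcal G'$ is an
isomorphism on generic fibers. Over each completion, it induces a generically
injective map between the finite flat identity components. The length of
$\omega$ is additive in exact sequences of finite flat groups, and it does not
decrease along a map that is generically an isomorphism \cite[\S3]{fargues}.
Hence $\#\omega_{\mathcal G}\leq\#\omega_{\mathcal G'}$, which proves
\eqref{eq:submodular}.

Now write $A_1\simeq A/G_0$ with $G_0\subseteq A[N]$. By \eqref{eq:submodular},
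the subgroups $G\subseteq A[N]$ that minimize $h(A/G)$ are closed under sums.
The largest of them is stable under $G_K$, and we let $A_2$ be the
corresponding quotient.
\end{proof}

\begin{theorem}\label{thm:elkies}
Given $g$, $k$, $\cF$ and $\varepsilon>0$, there are an integer $n$ and a
finite set of algebras with the following property. Consider the isogeny
classes of the simple primitive $k$-varieties $B$ of dimension $g$ with center
in $\cF$ and $h(B)\leq\log X$. All but $O(X^\varepsilon)$ of them contain a
variety defined over an extension of $k$ of degree at most $n$, and have their
endomorphism algebra in that set.
\end{theorem}
\begin{proof}
Put $h=\log X\geq2$. Let $Z$ be given by Proposition \ref{prop:descent}, let
$\Delta=\Delta(Z)$, and let $d$ be the degree of its field of definition. For
every $\theta>0$ we have
\begin{equation}\label{eq:degree}
d\leq C^{1+\omega(\Delta)}\leq C_\theta\Delta^\theta.
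\end{equation}
By Lemma \ref{lem:height}, $Z$ is isogenous over this field to a variety of
height at most $h(B^r)\leq Ch$. So \eqref{eq:isogeny} gives
$h(Z)\leq C(h+\log d)$, and Theorem \ref{thm:MW} gives $\Delta\leq(dh)^C$.
Taking $\theta$ small in \eqref{eq:degree}, we obtain
\[
\Delta\leq h^C,\qquad d\leq C\min(\Delta^{\eta/4},h^{1/2}),\qquad
h(Z)\leq Ch.
\]
Here $\eta$ is the least of the exponents of Theorem \ref{thm:main} for the
finitely many possible dimensions of $Z$.

We apply that theorem to each of the $O(\log h)$ ranges
$2^jD\leq\Delta<2^{j+1}D$, with $j\geq0$. The number of varieties $Z$ with
$\Delta\geq D$ is then at most
\[
\exp\bigl(ChD^{-\eta/4}+Ch^{1/2}\log h\bigr).
\]
For $D$ large in terms of $\varepsilon$, this is $O(X^\varepsilon)$. Each $Z$
determines the isogeny class of $B$.

If $\Delta<D$, then $d$ is bounded by \eqref{eq:degree}. The endomorphisms of
$Z$, and hence its simple factors, are then defined over a field of bounded
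degree. As in the proof of Theorem \ref{thm:coleman} there are finitely many
possibilities for $\End(Z)$, and so for $\End^0(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GL2}]
The CM varieties of dimension $g$ over fields of degree at most $d$ form
finitely many isomorphism classes over $\Qb$, by \cite[Theorem A]{os}, so we may
discard them. A non-CM variety of $\GL_2$-type over a field with a real place
is geometrically isogenous to a power of a building block with totally real
center \cite[Theorem 3.3 and Proposition 3.4]{guitart}. By Remark
\ref{rem:examples}, all the remaining varieties in the statement are primitive.
So (1) follows from Theorem \ref{thm:coleman}, and (2) from Theorem
\ref{thm:elkies}.
\end{proof}

\begin{remark}
The hypothesis on $\cF$ was used only to bound the image of $G_{k}$ in
$\Cl(F)$, in Proposition \ref{prop:descent}. For any totally real $F$ this
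image lies in $\Cl(F)[2]$, and the discriminant $d_F$ is at most
$C\Delta(Z)^C$. The conjectural bound $\#\Cl(F)[2]\leq d_F^{o(1)}$ would
therefore give \eqref{eq:degree}, and Theorem \ref{thm:elkies}, for all totally
real centers at once. Building blocks with CM center, which occur only over
totally imaginary fields, are not primitive and are not covered by our results.
\end{remark}

\end{document}
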